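\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\renewcommand{\AA}{{\mathbb A}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cD}{{\cal D}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cW}{{\cal W}}
\newcommand{\ga}{\mathfrak{a}}
\renewcommand{\gg}{\mathfrak{g}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gv}{\mathfrak{v}}
\newcommand{\gz}{\mathfrak{z}}
\newcommand{\on}{\operatorname}
\newcommand{\SL}{\on{SL}}
\newcommand{\PGL}{\on{PGL}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\ord}{\on{ord}}
\newcommand{\tr}{\on{tr}}
\newcommand{\pr}{\on{pr}}
\newcommand{\Wh}{\on{Wh}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\bs}{\backslash}
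\newtheorem{Lm}{Lemma}
\newtheorem{Th}{Theorem}
\newtheorem{Pp}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newenvironment{Prf}{\par\noindent {\it Proof }}{\ $\square$\par\medskip}
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step {#1}}.}

\begin{document}
\title{A Saito--Kurokawa lifting to the quaternionic group of type $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent{\scshape Abstract}\hskip 0.8em Let $G$ be the form of $E_8$ over $\QQ$ of rank four. To each Hecke eigenform of level one and weight $2k\ge 30$, with $k$ odd, we attach a quaternionic cusp form on $G$ of weight $k+13$, unramified at all primes. Its Hecke eigenvalues are those predicted by Arthur for the subgroup $\SL_2\cdot E_7$ of the dual group. The same holds for newforms of weight at least $30$ and root number $-1$ whose finite components are principal series. The cusp form is given by an explicit series. We prescribe its Fourier coefficients along the Heisenberg parabolic, compare them with a Fourier--Jacobi model along a second parabolic, and glue the two models.
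\end{abstract}

\bigskip
\centerline{\scshape 1. Introduction}

\bigskip\noindent
1.1 According to Arthur's conjectures \cite{A}, a cuspidal representation $\tau$ of $\PGL_2$ should give rise to non tempered automorphic representations of many other groups. The oldest instance is the Saito--Kurokawa lifting. It was extended to symplectic groups of higher rank by T.~Ikeda \cite{I2}, and to the hermitian form of $E_7$ by H.~Kim and T.~Yamauchi \cite{KY}. These lifts are holomorphic, and they are written as Fourier series along an abelian unipotent radical.

A group of type $E_8$ has neither a hermitian symmetric space nor a parabolic subgroup with abelian unipotent radical. The role of holomorphic forms is taken by the quaternionic modular forms (\cite{GW}, \cite{GGS}, \cite{P1}). Quaternionic liftings of Saito--Kurokawa type were found for $G_2$ by Gan and Gurevich \cite{GG} and for $\on{SO}(4,4)$ by Pollack \cite{P3}. Kim and Shan have conjectured one for $\on{U}(2,n)$ (\cite{KS}, Conjecture~6.2). The constructions of \cite{GG}, \cite{P3} use a theta correspondence inside a larger group, and no such correspondence is available for $E_8$. As far as we know, the explicit quaternionic forms on $E_8$ in the literature all come from Eisenstein series (\cite{G}, \cite{P2}).

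Let $G$ be the form of $E_8$ over $\QQ$ of rank four. Its dual group contains commuting subgroups $\SL_2$ and $E_7$. Mapping the parameter of $\tau$ to the first one, and Arthur's $\SL_2$ principally to the second one, one gets an Arthur parameter for $G$. The problem is to find a cusp form on $G$ with this parameter. We solve it for holomorphic $\tau$ under the hypotheses of Section~2.3 (cf.\ Theorem~\ref{Th1}), and we determine the Fourier coefficients of the lift (cf.\ Theorem~\ref{Th2}).

\medskip\noindent
1.2 The method comes from the work of V.~Lafforgue and S.~Lysenko \cite{LL} on the minimal automorphic sheaf of an even orthogonal group. They describe that sheaf by several {\it models}, one for each of three parabolic subgroups, each given by an explicit formula for the Fourier coefficients. Two models are compared over the intersection of the parabolics by a partial Fourier transform, and for the Heisenberg parabolic the comparison involves the Weil representation of a Jacobi group. They also observe that two compatible models for $P$ and $Q$ produce a function on the moduli stack of torsors under the whole group (\cite{LL}, Section~5.6).

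In \cite{LL} this last step gives only the pointwise Euler characteristic, and the sheaf itself is obtained by theta-lifting. We work with functions over $\QQ$, and the gluing is the whole construction. Our $P$-model is a Fourier series along the Heisenberg parabolic, with coefficients borrowed from the form of half-integral weight attached to $\tau$. Our $Q$-model pairs that form with the theta function of a quadratic space of dimension $27$.

Two other ideas are not ours. Proving modularity through Fourier--Jacobi coefficients is due to Ikeda (\cite{I1}, \cite{I2}), and the formulation by local Jacquet integrals to Ikeda and Yamana \cite{IY}. That a quaternionic form is characterized by its symmetries under our $P$ and $Q$ is the theme of Pollack's converse theorem \cite{P4}, the closest earlier work. We do not use that theorem, as our series can be estimated and glued directly.

\medskip\noindent
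1.3 {\scshape What is not proved} \ We assume that the weight of $\tau$ is at least $30$, so that the archimedean integrals converge absolutely. In level one this leaves out the three eigenforms of weights $18$, $22$ and $26$. We do not treat $\tau$ having a square-integrable finite component, and we make no claim about multiplicities.

\bigskip
\centerline{\scshape 2. Main results}

\bigskip\noindent
2.1 {\scshape Notation} \ Write $\AA$ for the adeles of $\QQ$, and $[H]=H(\QQ)\bs H(\AA)$ for a group $H$. Let $\psi$ be the character of $\AA/\QQ$ with $\psi_\infty(x)=e^{2\pi ix}$. Right translation by $g$ is denoted $R(g)$.

Let $J$ be the space of hermitian $3\times 3$ matrices over the definite rational octonions. It carries a cubic norm $\det$, a trace $\tr$, a trace form $(\,,)$ and an adjoint $y\mapsto y^\#$. Let $G$ be the group of type $E_8$ attached to $J$ as in \cite{P1}, with Lie algebra $\gg$. It is split over each $\QQ_p$. Its relative root system is of type $F_4$, with simple roots $\beta_1,\beta_2$ (long) and $\beta_3,\beta_4$ (short). Set
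$$
\theta=2\beta_1+3\beta_2+4\beta_3+2\beta_4,\qquad \eta=\theta-\beta_1 .
$$
For a long root $\alpha$ the root space is a line $\QQ X_\alpha$. For $i=1,2$ let $L_i\simeq\SL_2$ be the subgroup attached to $\beta_i$, and $B_i$ its standard Borel subgroup. They generate a subgroup $L\simeq \SL_3$.

Let $P=MN$ be the maximal parabolic subgroup obtained by omitting $\beta_1$, and $\bar P$ the opposite one. Then $N$ is a Heisenberg group of dimension $57$ with center $Z$, the root group of $\theta$. The derived group $M'$ of $M$ is simply connected of type $E_7$. Write $\nu$ for the character by which $M$ acts on $Z$. The modulus character of $P$ is $|\nu|^{29}$.

Let $Q$ be the maximal parabolic subgroup obtained by omitting $\beta_2$, and $V$ its unipotent radical. The coefficient of $\beta_2$ gives a grading $\gv=\gv_1\oplus\gv_2\oplus\gv_3$ with pieces of dimensions $54,27,2$. The group $L_1$ acts trivially on $\gv_2$, and $\gv_3=\langle X_\theta,X_\eta\rangle$ is its standard representation. The group $Y=V\cap M$ identifies with the additive group of $J$.

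Let $E$ be the dual of $\gn/\gz$. We view $e\in E$ also as a homomorphism $N\to{\mathbb G}_a$, and write $e\cdot m=e\circ\Ad(m)$ for $m\in M$. In Freudenthal's coordinates $e=(a,b,c,d)$ is given by the polynomial on $J$
$$
p_e(y)=e(\Ad(y)X_{\beta_1})=a\det y+(b,y^\#)+(c,y)+d .
$$
So $a=e(X_\eta)$, the restriction of $e$ to $\gv_2$ is $b\in J$, and $Y$ acts on $p_e$ by translations. Write $D$ for the quartic invariant on $E$, normalized by $D(0,b,0,d)=d\det b$. One has $D(e\cdot m)=\nu(m)^2D(e)$. Set $e_d=(0,1,0,d)$.

\begin{Def}
Let $\cH\subset J\otimes\CC$ be the set of points with positive definite imaginary part. Say that $e\in E(\RR)$ is {\it definite} if $D(e)\ne 0$ and $p_e$ has no zero in $\cH$.
\end{Def}

The lines through $\Ad(y)X_{\beta_1}$ with $y\in\pm\cH$ form an $M(\RR)$-orbit. So this property is preserved by $M(\RR)$.

\medskip\noindent
2.2 {\scshape Quaternionic forms} \ A maximal compact subgroup of $G(\RR)$ is $K=(\on{SU}(2)\times E_7)/\mu_2$. Write $\VV_\ell$ for its irreducible representation of dimension $2\ell+1$ trivial on $E_7$, and $\cD_\ell$ for the Schmid operator of \cite{P1}. A {\it quaternionic modular form of weight $\ell$} is an automorphic form $F:[G]\to\VV_\ell$ such that $F(g\kappa)=\kappa^{-1}F(g)$ for $\kappa\in K$, and $\cD_\ell F=0$.

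\medskip\noindent
2.3 {\scshape The lifting} \ Let $\tau$ be a cuspidal representation of $\PGL_2(\AA)$. We assume throughout that
\begin{itemize}
\item $\tau_\infty$ is the discrete series of weight $2k$, with $k\ge 15$;
\item each $\tau_p$ is a principal series $\pi(\mu_p,\mu_p^{-1})$;
\item $\epsilon(\frac12,\tau)=-1$.
\end{itemize}
The $\mu_p$ are unitary by the Ramanujan conjecture for holomorphic forms. Set $\ell=k+13$ and $\mu_\infty=\on{sgn}^\ell|\cdot|^{k-1/2}$. For a character $\mu$ of $\QQ_v^*$ let $I(\mu)$ be the space of smooth functions on $G(\QQ_v)$ with
$$
f(qg)=\mu(\nu(q))^{-1}|\nu(q)|^{-29/2}f(g),\qquad q\in\bar P(\QQ_v).
$$
Set $\Pi_p=I(\mu_p)$. This representation is irreducible (cf.\ Lemma~\ref{Lm_irr}).

\begin{Th}
\label{Th1}
There is a $G(\AA_f)$-equivariant embedding of $\otimes'_p\Pi_p$ into the space of cuspidal quaternionic modular forms of weight $k+13$ on $G$.
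\end{Th}

\begin{Cor}
\label{Cor1}
Let $k\ge 15$ be odd, and let $\tau$ be generated by a Hecke eigenform in $S_{2k}(\SL_2(\ZZ))$. There is a nonzero cuspidal Hecke eigenform of weight $k+13$ on $G$, unramified at all primes, whose adjoint $L$-function is
$$
L(s,\on{Sym}^2\tau)\prod_{r\in\{10,18,28\}}\ \prod_{j=0}^{r-1}L\Big(s+\frac{r-1}{2}-j,\tau\Big)\prod_{m}\ \prod_{j=-m}^m\zeta(s+j).
$$
Here $m$ runs through the exponents $1,5,7,9,11,13,17$ of $E_7$.
\end{Cor}

\noindent
2.4 {\scshape The form of half-integral weight} \ Write $\wt L_1$ for the metaplectic cover of $L_1$, and $u(x)$, $\bar u(x)$, $t(a)$ for the usual unipotent and diagonal elements. The Weil representation in which $u(x)$ acts by $\psi(xy^2)$ has $t(a)$ acting by $\phi(y)\mapsto\gamma_\psi(a)|a|^{1/2}\phi(ay)$. This defines a genuine character $\gamma_\psi$ of the covering torus. Let $\wt I(\mu)$ be the space of smooth genuine functions on $\wt L_1(\QQ_v)$ with
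$$
h(\bar u(x)t(a)g)=\gamma_\psi(a)\mu(a)^{-1}|a|^{-1}h(g).
$$
For $d\ne0$ set $\wt\cJ_d(h)=\int h(u(x))\psi(-dx)dx$. At a finite place this is defined by analytic continuation in $\mu$.

We recall some standard facts (\cite{W1}, \cite{W2}). The representation $\sigma_p=\wt I(\mu_p)$ is irreducible, and $\wt\cJ_d$ spans its space of $\psi(d\,\cdot)$-Whittaker functionals. The weights of $\wt I(\mu_\infty)$ lie in $\frac12+\ell+2\ZZ$. Its only nonzero proper closed subrepresentation is the discrete series $\sigma_\infty$ of highest weight $-k-\frac12$. The latter has no continuous $\psi(d\,\cdot)$-Whittaker functional for $d>0$, and for $d<0$ these are spanned by $\wt\cJ_d$.

By Waldspurger's theorem, the condition $\epsilon(\frac12,\tau)=-1$ implies that $\sigma=\otimes'_v\sigma_v$ is cuspidal automorphic. Fix a realization of its smooth vectors as cusp forms, and write $\Wh_d$ for the $d$-th Fourier coefficient. It vanishes for $d\ge 0$. For $d<0$ it is nonzero if and only if $L(\frac12,\tau\otimes\chi_d)\ne0$, where $\chi_d$ is the character of $\QQ(\sqrt d)$.

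Pick a finite set $S$ of places containing $\infty,2,3$ and those where $\tau$ ramifies. We take it so large that all the objects of Section~2.1 have good reduction outside $S$, and that Lemma~\ref{Lm_padic} holds. For $p\notin S$ we give volume one to the integral points of unipotent groups, and write $f^0$, $h^0$ for the spherical vectors with value $1$ at the identity. Set
\begin{equation}
\label{kappa}
\kappa_p=(1-\mu_p(p)p^{-29/2})(1-\mu_p(p)p^{-19/2})(1-\mu_p(p)p^{-11/2}).
\end{equation}
Set $\lambda_p(d)=\wt\cJ_{d_0}(h^0)$, where $d_0\in d\,\QQ_p^{*2}$ has valuation $0$ or $1$. This equals $1\pm\mu_p(p)p^{-1/2}$ in the first case, and $1-\mu_p(p)^2p^{-1}$ in the second. For $v\in S$ set $\kappa_v=\lambda_v(d)=1$. For $d<0$ define $c(d)\in\CC$ by
\begin{equation}
\label{def_c}
\Wh_d(\otimes h_v)=c(d)\prod_v\lambda_v(d)^{-1}\wt\cJ_d(h_v).
\end{equation}

\noindent
2.5 {\scshape $P$-model} \ In Section~4.2 we define a closed subrepresentation $\Pi_\infty\subset I(\mu_\infty)$. Set $\Pi=\otimes'_v\Pi_v$. For $D(e)\ne0$ the Jacquet integral
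$$
\cJ_e(f)=\int_{N(\QQ_v)}f(n)\psi(-e(n))\,dn
$$
defines a functional on $\Pi_v$ (cf.\ Section~4). For a definite $e\in E(\QQ)$ set
\begin{equation}
\label{def_W}
\cW_e(\otimes f_v)=c(D(e))\prod_v\big(\kappa_v\lambda_v(D(e))\big)^{-1}\cJ_e(f_v).
\end{equation}
We will see that $D(e)<0$ and that almost all factors equal $1$. For the other $e\in E(\QQ)$ set $\cW_e=0$. For $f\in\Pi$ and $g\in G(\AA)$ set
$$
\Phi_f(g)=\sum_{e\in E(\QQ)}\cW_e(R(g)f),\qquad\quad \Psi_f(g)=\sum_{e(X_\eta)=0}\cW_e(R(g)f).
$$

\begin{Pp}
\label{Pp_P}
1) For $m\in M(\QQ)$ one has $\cW_e\circ R(m)=\cW_{e\cdot m}$.\\
2) The two series
$$
\sum_e|\cW_e(R(g)f)|,\qquad \sum_{\gamma\in B_1(\QQ)\bs L_1(\QQ)}\ \sum_{e(X_\eta)\ne0}|\cW_e(R(\gamma g)f)|
$$
converge locally uniformly on $G(\AA)$, and have moderate growth on $G(\RR)$.
\end{Pp}

In particular $\Phi_f$ is left $P(\QQ)$-invariant, and $\Psi_f$ is left $(P\cap Q)(\QQ)$-invariant.

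\medskip\noindent
2.6 {\scshape $Q$-model} \ In Section~7.1 we identify the Fourier--Jacobi coefficients of $\Psi_f$ along $V$ with cusp forms in $\sigma$. This gives the following.

\begin{Pp}
\label{Pp_Q}
The function $\Psi_f$ is left $Q(\QQ)$-invariant.
\end{Pp}

\begin{Th}
\label{Th2}
For $K$-finite $f\in\Pi$ the series
$$
F_f(g)=\sum_{\gamma\in (L\cap Q)(\QQ)\bs L(\QQ)}\Psi_f(\gamma g)
$$
converges absolutely and is a cusp form on $G(\AA)$. Its constant term along $Z$ is $\Phi_f$.
\end{Th}

\begin{Cor}
\label{Cor2}
The $e$-th Fourier coefficient of the lift along $N$ is $\cW_e$. It is a nonzero functional if and only if $e$ is definite and $L(\frac12,\tau\otimes\chi_{D(e)})\ne0$.
\end{Cor}

\bigskip
\centerline{\scshape 3. Characters of the Heisenberg group}

\bigskip\noindent
3.1 Let $H$ be the standard Levi subgroup of $P\cap Q$. It normalizes $L_1$. Call $b\in J(\RR)$ definite if $b$ or $-b$ is positive definite.

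\begin{Lm}
\label{Lm_def}
1) An element $e=(0,b,c,d)\in E(\RR)$ is definite if and only if $b$ is definite and $D(e)<0$.\\
2) The definite elements of $E(\RR)$ form a single $M(\RR)$-orbit. None of them vanishes on the plane $\langle X_\eta,X_{\eta-\beta_2}\rangle$.\\
3) The group $H(\QQ)$ acts transitively on the definite $b\in J(\QQ)$.\\
4) The definite $e\in E(\QQ)$ with $a=0$, $b=1$ are the $e_d\cdot y$ with $d<0$, $y\in Y(\QQ)$, and this presentation is unique.
\end{Lm}

\begin{Prf}
The group $H$ acts on $\gv_2$ through the structure group of $J$. The kernel is the subgroup of the center of $H$ on which $\beta_1+2\beta_2$ is trivial, which is a $\Gm$. So $H$ surjects onto the structure group on points over any field of characteristic zero.

1) Assume first that $\det b\ne0$. Acting by $Y(\RR)$ and $H(\RR)$, we may assume $c=0$ and $b=\on{diag}(b_1,b_2,b_3)$. For a positive diagonal $y$ we get
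$$
p_e(iy)=d-(b_1y_2y_3+b_2y_1y_3+b_3y_1y_2).
$$
This has a zero if $b$ is indefinite, or if $b$ is definite and $D(e)=d\det b>0$. If $b$ is definite and $D(e)<0$, then $e$ is conjugate to $e_{-1}$. One has
$$
2i\,p_{e_{-1}}(y)=\det(y+i)-\det(y-i).
$$
This does not vanish on $\cH$, since the Cayley transform gives $|\det(y-i)|<|\det(y+i)|$ there.

The $M(\RR)$-orbits in $\{D\ne0\}$ are open, so definiteness is an open condition. A degenerate $b$ is a limit of indefinite nondegenerate ones. Hence $e$ is not definite when $\det b=0$.

2) If $a\ne0$ then $p_e$ is a nonconstant affine function of the entry $y_{11}$ for generic values of the other entries. So $p_e$ has a real zero. The lines through $X_{\beta_1}$ and $X_\eta$ are $M(\RR)$-conjugate, hence every $e$ is conjugate to one with $a=0$. Now 1) gives the first claim. For the second, $X_{\eta-\beta_2}$ is an element of rank one in $\gv_2$, and it pairs nontrivially with any definite $b$.

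3) The structure group contains $-1$, and the stabilizer of $1\in J$ in it is of type $F_4$. A positive definite $b$ is conjugate to $1$ over $\RR$. The Galois cohomology of $F_4$ over $\QQ$ injects into that over $\RR$ (\cite{PR}, Chapter~6). So $b$ is conjugate to $1$ over $\QQ$.

4) The quadratic form $\tr(y^\#)$ is nondegenerate. So a unique translation removes the linear term of $p_e$, and 1) applies.
\end{Prf}

\noindent
3.2 We will need the following facts at the finite places.

\begin{Lm}
\label{Lm_padic}
Let $e\in E(\QQ_p)$ and $d=D(e)\ne0$.\\
1) One has $e\in e_d\cdot M'(\QQ_p)$. For all but finitely many $p$, if $e$ is integral and $d$ is a unit then $e\in e_d\cdot M'(\ZZ_p)$.\\
2) The homomorphism $e$ is nontrivial on the stabilizer in $N(\QQ_p)$ of any point of $(\bar P\bs G)(\QQ_p)$ outside the open $N$-orbit.
\end{Lm}

\begin{Prf}
1) The variety $\{D=d\}$ is homogeneous under $M'$, and the stabilizers are simply connected of type $E_6$ \cite{H}. Their Galois cohomology over $\QQ_p$ is trivial by Kneser's theorem, which gives the first claim. The map $(m,d)\mapsto e_d\cdot m$ onto $\{D\ne0\}$ is smooth, and its fibres are torsors under connected groups. This remains true over $\ZZ_p$ for almost all $p$. Apply Lang's theorem and Hensel's lemma.

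2) Using the Killing form, view $e$ as an element of $\bar\gn$. It lies in the even nilpotent orbit $A_2$, and $\bar P$ is its Jacobson--Morozov parabolic. So $\Ad(G)e\cap\bar\gn=\Ad(\bar P)e$, and the centralizer of $e$ lies in $\bar P$ (\cite{C}, Chapter~5). It follows that $\bar\gn$ is the only conjugate of $\bar\gn$ containing $e$.

Write the given point as $\bar Pwmn$, with $w$ in the Weyl group, $m\in M$, $n\in N$. If $e$ is trivial on its stabilizer, then $e\cdot m^{-1}$ is trivial on $N\cap w^{-1}\bar Pw$. Comparing root spaces, we get $e\cdot m^{-1}\in\Ad(w^{-1})\bar\gn$. So $w$ lies in the Weyl group of $M$, and the point is in the open orbit.
\end{Prf}

\bigskip
\centerline{\scshape 4. Jacquet integrals}

\bigskip\noindent
4.1 {\scshape Finite places} \ Set $\mu_s=\mu_p|\cdot|^s$ and $t=p^{-s}$. Extend $f\in\Pi_p$ to $f_s\in I(\mu_s)$, keeping its restriction to a hyperspecial maximal compact subgroup. The latter preserves a norm on $\gg(\QQ_p)$ with $\|X_{-\theta}\|=1$. Let $N_j\subset N(\QQ_p)$ be the set where $\|\Ad(n^{-1})X_{-\theta}\|=p^j$. It is empty for $j<0$. The coordinates of $\log n$ occur among those of $\Ad(n^{-1})X_{-\theta}$, so $\on{vol}(N_j)\le C_p\,p^{57j}$. For $\on{Re}s$ large we get
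\begin{equation}
\label{series}
\cJ_e(f_s)=\sum_{j\ge0}a_jt^j,\qquad |a_j|\le C_f\,p^{57j}.
\end{equation}
If $p\notin S$ and $f=f^0$, one may take $C_f=1$, and $a_0=1$ for integral $e$.

\begin{Lm}
\label{Lm_poly}
If $D(e)\ne0$ then (\ref{series}) is a polynomial in $t$. For every $s$ the resulting functional $\cJ_e$ is nonzero and spans the space of $(N,\psi\circ e)$-equivariant functionals on $I(\mu_s)$.
\end{Lm}

\begin{Prf}
Consider sections with coefficients in $\CC[t,t^{-1}]$. By Lemma~\ref{Lm_padic} and (\cite{BZ}, Section~6), the space of sections over the complement of the open orbit has no nonzero $(N,\psi\circ e)$-coinvariants. So, modulo vectors $R(n)f'-\psi(e(n))f'$, any section is congruent to one with compact support in the open orbit $N(\QQ_p)$. On such sections $\cJ_e$ is a Fourier transform, and it is the unique equivariant functional up to a multiple.
\end{Prf}

At every place a change of variables gives, for $m\in M(\QQ_v)$,
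\begin{equation}
\label{equiv}
\cJ_e(R(m)f)=\mu(\nu(m))^{-1}|\nu(m)|^{29/2}\cJ_{e\cdot m}(f),\qquad f\in I(\mu).
\end{equation}

\begin{Lm}
\label{Lm_irr}
The representation $\Pi_p$ is irreducible.
\end{Lm}

\begin{Prf}
By the duality of \cite{Au}, it suffices to treat the representation induced from the Steinberg representation of $M$ twisted by $\mu_p\circ\nu$. If $\mu_p^2\ne1$, the inducing representation is not fixed by the relative Weyl group, and we are done. If $\mu_p^2=1$, it suffices by Harish-Chandra's criterion to see that the Plancherel measure vanishes at $s=0$. By (\cite{Sh}, Section~3), this measure is a product of $\gamma$-factors. Those attached to $\gn/\gz$ are regular and nonzero at $s=0$. Those attached to $\gz$ are Tate's factors at $\pm2s$, and they vanish.
\end{Prf}

\noindent
4.2 {\scshape The real place} \ Choose $K$ so that the Cartan involution sends $X_\theta$ to $-X_{-\theta}$. Let $\pr:\gg(\RR)\to\mathfrak{su}(2)$ be the $K$-equivariant projection, and set $v(g)=\pr(\Ad(g^{-1})X_{-\theta})$. This vector is never zero. Define
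$$
f_\ell(g)=\frac{v(g)^\ell}{\|v(g)\|^{2\ell+1}}\in\VV_\ell ,
$$
where $v^\ell$ is projected to the harmonic part $\VV_\ell$ of the $\ell$-th symmetric power. Since $\ell+1=(k-\frac12)+\frac{29}{2}$, the coordinates of $f_\ell$ lie in $I(\mu_\infty)$. Let $\Pi_\infty$ be the closed subrepresentation they generate. We use two results of Pollack.

\begin{itemize}
\item[(a)] One has $\cD_\ell f_\ell=0$. This is the section defining the quaternionic Eisenstein series (\cite{P1}, \cite{P2}).
\item[(b)] Let $e\ne0$, and assume that $p_e$ has a zero in $\cH$. Let $W:G(\RR)\to\VV_\ell$ be smooth of moderate growth, with $W(ng\kappa)=\psi(e(n))\kappa^{-1}W(g)$ and $\cD_\ell W=0$. Then $W=0$ (\cite{P1}, Theorem~1.2.1, cf.\ also \cite{Wa}).
\end{itemize}

By the Gindikin--Karpelevich formula, the sections of $I(|\cdot|^s)$ are integrable over $N(\RR)$ for $s>27/2$. As $k\ge15$, this applies to $I(\mu_\infty)$. So there is $A$ such that, uniformly in $e\in E(\RR)$,
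\begin{equation}
\label{crude}
|\cJ_e(R(g)f)|\le C\|g\|^A\sup_K|f| .
\end{equation}

\begin{Pp}
\label{Pp_real}
Let $D(e)\ne0$. Then $\cJ_e$ is nonzero on $\Pi_\infty$ if and only if $e$ is definite.
\end{Pp}

\begin{Prf}
If $e$ is not definite, apply (b) to $W(g)=\cJ_e(R(g)f_\ell)$.

Suppose that $\cJ_e$ vanishes on $\Pi_\infty$ for some definite $e$. By (\ref{equiv}) and Lemma~\ref{Lm_def}, it then vanishes for all $e$ with $D(e)\ne0$, hence for all $e$ by continuity. So the continuous integrable function $n\mapsto\int_{Z(\RR)}f_\ell(zn)dz$ on $(N/Z)(\RR)$ has zero Fourier transform, and is zero. On the other hand, $\pr(X_\theta)=-\pr(X_{-\theta})$, and $\pr$ kills the coroot of $\theta$. This gives $v(\exp(xX_\theta))=(1+x^2)v(1)$. So the value at $n=1$ is $f_\ell(1)\int(1+x^2)^{-\ell-1}dx\ne0$, a contradiction.
\end{Prf}

\bigskip
\centerline{\scshape 5. Local comparison of $P$ and $Q$-models}

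\bigskip\noindent
5.1 Fix a place $v$. The restriction of $e_0$ to $\exp(\gv_2\oplus\gv_3)$ is $L_1$-invariant. The quotient of $V$ by its kernel is a Heisenberg group with symplectic space $\gv_1$. Let $\omega$ be the Weil representation of $V\rtimes\wt L_1$ with central character $\psi\circ e_0$. We realize it on the Schwartz space $\cS(Y(\QQ_v))$, where the subgroup $YN$ acts by
$$
\omega(y')\phi(y)=\phi(y+y'),\qquad \omega(n)\phi(y)=\psi((e_0\cdot y)(n))\phi(y).
$$
In particular, $u(x)$ acts by $\psi(x\tr(y^\#))$.

The form $\tr(y^\#)$ is the sum of a hyperbolic plane, of $\langle-1\rangle$, and of three copies of minus the octonion norm. Any multiple of the octonion norm has trivial Weil index at each place. So
$$
\omega(t(a))\phi(y)=\ov{\gamma_\psi(a)}\,|a|^{27/2}\phi(ay).
$$
The functional $\Lambda(\phi)=\int\phi(y)dy$ is invariant under $Y$ and under the $\bar u(x)$. The element $t(a)$ multiplies it by $\ov{\gamma_\psi(a)}|a|^{-27/2}$.

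\begin{Pp}
\label{Pp_FJ}
For $f\in\Pi_v$ and $\phi\in\cS(Y(\QQ_v))$ there is a unique $\cF(f,\phi)\in\sigma_v$ such that, for all $d\ne0$ and $g\in\wt L_1(\QQ_v)$,
\begin{equation}
\label{FJ}
\wt\cJ_d(R(g)\cF(f,\phi))=\int_{Y(\QQ_v)}\ov{(\omega(g)\phi)(y)}\ \cJ_{e_d}(R(yg)f)\,dy .
\end{equation}
\end{Pp}

\begin{Prf}
Uniqueness holds because $\sigma_v$ is irreducible and $\wt\cJ_{-1}$ is nonzero on it.

\Step1 Let $f\in I(\mu)$ with $|\mu|=|\cdot|^s$, $s>27/2$. Note that $V=Y(V\cap N)$. Set
\begin{equation}
\label{def_F}
\cF(f,\phi)(g)=\int_{Y\bs V}f(xg)\,\ov{\Lambda(\omega(xg)\phi)}\,dx .
\end{equation}
The integrand is left $Y$-invariant, and the integral converges absolutely. The element $\bar u(x')$ lies in $\bar P$, normalizes $V$ and $Y$, and fixes $\Lambda$. So (\ref{def_F}) is left invariant under it. Conjugation by $t(a)$ multiplies the measure on $Y\bs V$ by $|a|^{27}$, and $\nu(t(a))=a$. So left translation by $t(a)$ multiplies (\ref{def_F}) by
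$$
|a|^{27}\cdot\mu(a)^{-1}|a|^{-29/2}\cdot\gamma_\psi(a)|a|^{-27/2}=\gamma_\psi(a)\mu(a)^{-1}|a|^{-1}.
$$
Thus $\cF(f,\phi)\in\wt I(\mu)$. By definition, $R(g)\cF(f,\phi)=\cF(R(g)f,\omega(g)\phi)$.

The group $N$ is the product of $V\cap N$ and the group of the $u(x)$. The form $e_d-e_0$ is $Y$-invariant, and its value on $X_{\beta_1}$ is $d$. Fubini's theorem gives
$$
\wt\cJ_d(\cF(f,\phi))=\int_Y\ov{\phi(y)}\int_Nf(n)\psi(-(e_d\cdot y)(n))\,dn\,dy=\int_Y\ov{\phi(y)}\,\cJ_{e_d\cdot y}(f)\,dy .
$$
Together with (\ref{equiv}) this proves (\ref{FJ}) in the range of convergence.

\Step2 Let $v=\infty$. Step~1 applies to $\mu_\infty$. Since $e_1$ is not definite, Proposition~\ref{Pp_real} and (\ref{FJ}) show that $\wt\cJ_1$ kills all translates of $\cF(f,\phi)$. The vectors with this property form a proper closed subrepresentation of $\wt I(\mu_\infty)$, so they lie in $\sigma_\infty$.

\Step3 Let $v=p$. For $\on{Re}s$ large, $\cF(f_s,\phi)$ is fixed by a compact open subgroup independent of $s$. Identify the spaces of its fixed vectors in the various $\wt I(\mu_s)$ with one finite-dimensional space. On this space the functionals $\wt\cJ_d\circ R(g)$ are Laurent polynomials in $t$, and finitely many of them form a basis of the dual space at $s=0$. By Lemma~\ref{Lm_poly}, the right hand side of (\ref{FJ}) for $f_s$ is also a Laurent polynomial in $t$. By Cramer's rule, $\cF(f_s,\phi)$ is rational in $t$ and regular at $s=0$. Its value there satisfies (\ref{FJ}).
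\end{Prf}

\noindent
5.2 {\scshape The unramified case} \ Let $p\notin S$, and let $\phi^0$ be the characteristic function of $Y(\ZZ_p)$. We use Karel's formula (\cite{K}, cf.\ also \cite{KY}): for $\on{Re}r$ large,
\begin{equation}
\label{Karel}
\int_{J(\QQ_p)}\rho(x)^{-r}\psi(\tr x)\,dx=(1-p^{-r})(1-p^{4-r})(1-p^{8-r}).
\end{equation}
Here $\rho(x)=\max(1,\|x\|,\|x^\#\|,|\det x|)$.

\begin{Lm}
\label{Lm_unr}
One has $\cF(f^0,\phi^0)=\kappa_ph^0$. Hence $\cJ_{e_d}(f^0)=\kappa_p\wt\cJ_d(h^0)$ for all $d\ne0$. If $e$ is integral and $D(e)$ is a unit, then $\cJ_e(f^0)=\kappa_p\lambda_p(D(e))$. The same identities hold for $\mu_s$ in place of $\mu_p$.
\end{Lm}

\begin{Prf}
The last two identities follow from the first, by (\ref{FJ}), (\ref{equiv}) and Lemma~\ref{Lm_padic}. For the first we may assume $\mu=|\cdot|^s$ with $\on{Re}s$ large. Set $r=s+29/2$.

The vector $\cF(f^0,\phi^0)$ is spherical, so it suffices to find its value at $1$. For $n\in V\cap N$, the number $\Lambda(\omega(n)\phi^0)$ vanishes unless the $\gv_1$-component of $n$ is integral. So this value is
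$$
\int\|\Ad(\exp(x+wX_\eta+zX_\theta))X_{-\theta}\|^{-r}\,\psi(\tr x)\,dx\,dw\,dz ,
$$
where $x\in\gv_2\simeq J$ and $w,z\in\QQ_p$.

The element $\exp(wX_\eta+zX_\theta)$ sends $X_{-\theta}$ to a vector with coordinates $1,z,w,z^2,wz$, up to signs, along $X_{-\theta},\theta^\vee,X_{-\beta_1},X_\theta,X_\eta$. The element $\exp x$ fixes the last three vectors and sends $\theta^\vee$ to $\theta^\vee-x$. It lies in the centralizer $E_7$ of $L_1$, for which $X_{-\theta}$ and $X_\eta$ are opposite extremal vectors of a $56$-dimensional representation. So it sends $X_{-\theta}$ to $(1,x,x^\#,\det x)$ up to units. After rescaling $w$ by a unit, the norm in the integrand is
$$
\max\big(1,\ \|x\|,\ \|x^\#\|,\ |\det x+wz|,\ |w|,\ |z|,\ \|zx\|,\ |z|^2\big).
$$

Assume $|z|>1$. Set $C(x)=\max(|z|^2,\|zx\|,\|x^\#\|)$ and $w'=w+z^{-1}\det x$. The norm becomes $\max(C(x),|zw'|,|w'-z^{-1}\det x|)$. If we add to $x$ an element of norm $\le|z|$, then $C(x)$ does not change, and $z^{-1}\det x$ changes by at most $C(x)$. The character $\psi(\tr x)$ is nontrivial on these elements, so this range contributes zero.

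Assume $|z|\le1$. The norm is $\max(\rho(x),|w|)$, and the integral over $w$ gives $\rho(x)^{1-r}(1-p^{-r})/(1-p^{1-r})$. By (\ref{Karel}) the total is $(1-p^{-r})(1-p^{5-r})(1-p^{9-r})$, which is (\ref{kappa}).
\end{Prf}

In particular, almost all factors in (\ref{def_W}) equal $1$.

\bigskip
\centerline{\scshape 6. Convergence of the $P$-model}

\bigskip\noindent
6.1 {\it Proof of Proposition~\ref{Pp_P}, part 1)} \ One has
\begin{equation}
\label{equiv_Mp}
\wt\cJ_d(R(t(a))h)=\gamma_\psi(a)\mu_v(a)^{-1}|a|\,\wt\cJ_{da^2}(h).
\end{equation}
For $a\in\QQ^*$ automorphy gives $\Wh_d\circ R(t(a))=\Wh_{da^2}$. The product over all places of the factors $\gamma_\psi(a)|a|$ is $1$, and $\lambda_v(d)$ depends only on the square class of $d$. So
\begin{equation}
\label{c_square}
c(da^2)=c(d)\prod_v\mu_v(a)^{-1}.
\end{equation}
Apply this with $a=\nu(m)$, and use (\ref{equiv}) and $D(e\cdot m)=\nu(m)^2D(e)$. $\square$

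\medskip\noindent
6.2 {\scshape Bounds for the coefficients}

\begin{Lm}
\label{Lm_degree}
Let $f\in\Pi_p$. There is $C$ such that, whenever $D(e)\ne0$, the polynomial (\ref{series}) has degree at most $C+\ord_pD(e)$. If $p\notin S$, $f=f^0$ and $e$ is integral, one may take $C=5$.
\end{Lm}

\begin{Prf}
Let $T_s:I(\mu_s)\to I(\mu_s^{-1})$ be the standard intertwining operator. It is rational in $t$ and generically invertible. Write $\cJ^-_e$ for the Jacquet integral on the target. By Lemma~\ref{Lm_poly},
$$
\cJ_e=\gamma_e(t)\,\cJ^-_e\circ T_s
$$
for a nonzero rational function $\gamma_e$. By (\ref{equiv}), $\gamma_{e\cdot m}=\mu_s(\nu(m))^2\gamma_e$. Write $\deg$ for the order of pole at $t=\infty$. Then $\deg\gamma_e-\ord_pD(e)$ is constant on each $M(\QQ_p)$-orbit. By Lemma~\ref{Lm_padic} and the relation $e_d\cdot t(a)=e_{da^2}$, these orbits correspond to the square classes of $D(e)$, so there are finitely many.

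The section $T_sf_s$ is a finite combination of standard sections, with rational coefficients independent of $e$. On a standard section $\cJ_e^-$ is a polynomial in $t^{-1}$. The first claim follows.

In the spherical case $T_sf^0_s$ is a multiple of the spherical vector, on which $\cJ_e^-$ equals $1+O(t^{-1})$ for integral $e$. So $\deg\cJ_e(f_s^0)-\ord_pD(e)$ is constant on the integral points of an orbit. Each orbit contains some $e_d$ with $\ord_pd\in\{0,1\}$. For it the degree is at most $3+2$ by Lemma~\ref{Lm_unr}.
\end{Prf}

\begin{Lm}
\label{Lm_coef}
Let $f'\in\otimes'_p\Pi_p$. For $f_\infty\in\Pi_\infty$ write $\cW_e(f_\infty\otimes f')=\alpha_e(f')\cJ_e(f_\infty)$, with $\alpha_e$ given by (\ref{def_W}). Then $\alpha_e(f')$ vanishes outside a lattice in $E(\QQ)$, and $|\alpha_e(f')|\le C\|e\|^A$ for some $C,A$.
\end{Lm}

\begin{Prf}
We may assume $f'=\otimes f_p$. If $\alpha_e(f')\ne0$ then $\psi\circ e$ is trivial on the stabilizer of $f'$ in $N(\AA_f)$. This gives the lattice. In particular, $D(e)$ has bounded denominator.

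Let $S'$ consist of $S$ and the primes with $f_p\ne f^0$. For $p\notin S'$ not dividing $D(e)$, the local factor is $1$ by Lemma~\ref{Lm_unr}. For $p\notin S'$ dividing $D(e)$, it is at most $p^{A_1\ord_pD(e)}$ with an absolute constant $A_1$. This follows from (\ref{series}) and Lemma~\ref{Lm_degree}, since $|\kappa_p\lambda_p|$ is bounded below uniformly in $p$. For the finitely many $p\in S'$ the same bound holds up to a constant. So the product over $p$ is bounded by a power of $|D(e)|$, up to a constant.

It remains to bound $c(d)$ polynomially. By (\ref{c_square}) we may assume that $d$ is a squarefree integer. We evaluate (\ref{def_c}) on a suitable vector. For $p\notin S$ take $h_p=h^0$, so that the factor is $1$. For a prime $p\in S$, the number $d$ stays in a compact subset of $\QQ_p^*$, and $\wt\cJ_d(h)$ is locally constant in $d$. So one may take $h_p$ in a fixed finite set with $|\wt\cJ_d(h_p)|\ge1$. Take $h_\infty=R(t(|d|^{-1/2}))h_1$ for a fixed $h_1$ with $\wt\cJ_{-1}(h_1)=1$. By (\ref{equiv_Mp}), $|\wt\cJ_d(h_\infty)|$ is a power of $|d|$. The resulting cusp forms are right translates of finitely many bounded functions, so their Fourier coefficients are uniformly bounded. The bound for $c(d)$ follows.
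\end{Prf}

\noindent
6.3 {\it Proof of Proposition~\ref{Pp_P}, part 2)} \ Replacing $f$ by a translate, we may assume $g\in G(\RR)$. We may also assume $f=f_\infty\otimes f'$. For $X\in\gn(\RR)$ one has
$$
2\pi i\,e(X)\,\cJ_e(R(g)f_\infty)=\cJ_e\big(R(g)\,(\Ad(g^{-1})X)f_\infty\big).
$$
Iterating this and using (\ref{crude}), we get for any $X_1,\dots,X_r\in\gn(\RR)$
\begin{equation}
\label{decay}
|\cJ_e(R(g)f_\infty)|\le C_r\|g\|^A\prod_{i=1}^r\frac{\|\Ad(g^{-1})X_i\|}{|e(X_i)|} .
\end{equation}
Take for all $X_i$ a unit vector on which $|e|$ is largest. For a fixed large $r$, Lemma~\ref{Lm_coef} gives the claim for the first series.

For the second, represent the cosets by $\gamma\in\SL_2(\ZZ)$ whose norm is comparable to that of their bottom row. The finite components of these $\gamma$ move $f'$ within a finite set. So Lemma~\ref{Lm_coef} holds uniformly in $\gamma$, and $|e(X_\eta)|$ is bounded below on the nonzero terms.

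In the plane $\gv_3(\RR)$, the vector $\Ad(\gamma^{-1})X_\theta$ has length comparable to $\|\gamma\|$, and $\gamma$ preserves areas. So there is $X\in X_\eta+\RR X_\theta$ with $\|\Ad(\gamma^{-1})X\|\le C\|\gamma\|^{-1}$. Note that $e(X)=e(X_\eta)$. Apply (\ref{decay}) to $\gamma g$, with $r_1$ vectors chosen as before and $r_2$ copies of $X$. The general term is then at most a constant times
$$
\|e\|^{A-r_1}\ \|\gamma\|^{B(1+r_1)-r_2}\ \|g\|^{B(1+r_1+r_2)},
$$
where $A,B$ do not depend on $r_1,r_2$. Choose $r_1$ large, then $r_2$ large. $\square$

\medskip
The same estimates apply to the derivatives of $f_\infty$, so all our series are smooth and may be differentiated termwise.

\bigskip
\centerline{\scshape 7. Gluing the two models}

\bigskip\noindent
7.1 {\it Proof of Proposition~\ref{Pp_Q}} \ The group $Q(\QQ)$ is generated by $(P\cap Q)(\QQ)$ and $L_1(\QQ)$, so it suffices to prove invariance under $L_1(\QQ)$. By Lemma~\ref{Lm_def}, $\Psi_f=\sum_b\Psi_{f,b}$, where $b\in J(\QQ)$ is definite and $\Psi_{f,b}$ collects the terms $e=(0,b,c,d)$. By Lemma~\ref{Lm_def} and Proposition~\ref{Pp_P}, each $\Psi_{f,b}$ is a left translate of $\Psi_{f,1}$ by an element of $H(\QQ)$. As $H$ normalizes $L_1$, it suffices to treat
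$$
\Psi_{f,1}(g)=\sum_{d<0}\ \sum_{y\in Y(\QQ)}\cW_{e_d}(R(yg)f).
$$

Assume $f$ factorizable. For a factorizable $\phi\in\cS(Y(\AA))$ consider the theta function on $V(\AA)\rtimes\wt L_1(\AA)$
$$
\vartheta_\phi(x)=\sum_{y\in Y(\QQ)}(\omega(x)\phi)(y).
$$
It is left invariant under $V(\QQ)\rtimes L_1(\QQ)$. For $g\in\wt L_1(\AA)$ set
$$
\xi(g)=\int_{[V]}\Psi_{f,1}(xg)\,\ov{\vartheta_\phi(xg)}\,dx .
$$
Integrate first over $[V\cap N]$. The terms indexed by $y$ in the two series transform by the character $\psi\circ(e_0\cdot y)$ of this group, and these characters are distinct. So only equal indices survive, and the sum over $y$ unfolds the integral over $[Y]$. With the measures suitably normalized we get
$$
\xi(g)=\sum_{d<0}\int_{Y(\AA)}\ov{(\omega(g)\phi)(y)}\ \cW_{e_d}(R(yg)f)\,dy .
$$

By Proposition~\ref{Pp_FJ} and Lemma~\ref{Lm_unr}, $h=\otimes_v\kappa_v^{-1}\cF(f_v,\phi_v)$ is a well-defined vector in $\sigma$. By (\ref{def_c}), (\ref{def_W}) and (\ref{FJ}), the $d$-th term above equals $\Wh_d(R(g)h)$. Since $\Wh_d=0$ for $d\ge0$, the function $\xi$ is the cusp form attached to $h$. In particular, $\xi(\gamma)=\xi(1)$ for $\gamma\in L_1(\QQ)$.

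Substituting $x\mapsto\gamma x\gamma^{-1}$ in the integral for $\xi(\gamma)$, we see that the continuous function
$$
x\mapsto\Psi_{f,1}(\gamma x)-\Psi_{f,1}(x)
$$
on $[V]$ is orthogonal to all $\vartheta_\phi$. It transforms by $\psi\circ e_0$ under $\exp(\gv_2\oplus\gv_3)(\AA)$. The $\vartheta_\phi$ span a dense subspace of the square-integrable functions with this property. So the function is zero. Evaluate it at $x=1$, and replace $f$ by its translates. $\square$

\medskip\noindent
7.2 {\it Proof of Theorem~\ref{Th2}} \ In this proof we write groups for their groups of rational points when they index a sum. The space $\ga=\langle X_\theta,X_\eta,X_{\eta-\beta_2}\rangle$ is a $3$-dimensional irreducible representation of $L$, and $L\cap Q$ is the stabilizer of the plane $\gv_3\subset\ga$.

\Step1 The group $L_2\subset M$ acts on $\langle X_\eta,X_{\eta-\beta_2}\rangle$ by the standard representation. By Lemma~\ref{Lm_def}, a definite $e\in E(\QQ)$ vanishes on exactly one line in this plane. This line is spanned by $\Ad(\gamma^{-1})X_\eta$ for a unique $\gamma\in B_2\bs L_2$. By Proposition~\ref{Pp_P},
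\begin{equation}
\label{Phi_Psi}
\Phi_f(g)=\sum_{\gamma\in B_2\bs L_2}\Psi_f(\gamma g).
\end{equation}

\Step2 The set $(L\cap Q)\bs L$ parametrizes the rational planes in $\ga$. A plane other than $\gv_3$ meets $\gv_3$ in a line. The lines in $\gv_3$ are parametrized by $B_1\bs L_1$, and the planes containing $X_\theta$ by $B_2\bs L_2$. So the nontrivial cosets are uniquely represented by the products $\gamma_2\gamma_1$, where $\gamma_1\in B_1\bs L_1$, and $\gamma_2\in B_2\bs L_2$ is nontrivial. Together with (\ref{Phi_Psi}) this gives
\begin{equation}
\label{two_models}
F_f(g)=\sum_{\gamma\in(L\cap Q)\bs L}\Psi_f(\gamma g)=\Psi_f(g)+\sum_{\gamma_1\in B_1\bs L_1}(\Phi_f-\Psi_f)(\gamma_1g).
\end{equation}
By Proposition~\ref{Pp_P}, both expressions converge absolutely.

The first expression is well defined by Proposition~\ref{Pp_Q}, and it is left $L(\QQ)$-invariant. In the second one, $\Psi_f$ is $Q(\QQ)$-invariant, $\Phi_f-\Psi_f$ is $(P\cap Q)(\QQ)$-invariant, and $B_1\bs L_1=(P\cap Q)\bs Q$. So $F_f$ is also left $Q(\QQ)$-invariant. Since $Q(\QQ)$ is a maximal subgroup of $G(\QQ)$ not containing $L(\QQ)$, the function $F_f$ is left $G(\QQ)$-invariant.

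The map $f\mapsto F_f$ commutes with right translations and with the action of $\gg$. The representation $I(\mu_\infty)$ has an infinitesimal character. By Proposition~\ref{Pp_P} and strong approximation, $F_f$ has moderate growth. So it is an automorphic form.

\Step3 If $\gamma_1\notin B_1$ then $\Ad(\gamma_1)X_\theta$ has a nonzero component along $X_\eta$. So for $e(X_\eta)\ne0$ the function $g\mapsto\cW_e(R(\gamma_1g)f)$ transforms under $Z(\AA)$ by a nontrivial character of $[Z]$. The remaining terms of (\ref{two_models}) are $Z(\AA)$-invariant, and their sum is $\Phi_f$. So $\Phi_f$ is the constant term of $F_f$ along $Z$.

No definite $e$ vanishes on $\ga$, by Lemma~\ref{Lm_def}. Hence the constant term of $F_f$ along $\exp\ga$ is zero. Each of the three roots occurring in $\ga$ involves all four simple roots. So $\exp\ga$ is a normal subgroup of the unipotent radical of every proper standard parabolic subgroup, and $F_f$ is cuspidal. $\square$

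\medskip\noindent
7.3 {\it Proof of Corollary~\ref{Cor2}} \ The first claim follows from Theorem~\ref{Th2}. For definite $e$, all the local functionals in (\ref{def_W}) are nonzero, by Lemma~\ref{Lm_poly} and Proposition~\ref{Pp_real}. So $\cW_e\ne0$ if and only if $c(D(e))\ne0$. By Section~2.4, this means that $L(\frac12,\tau\otimes\chi_{D(e)})\ne0$. $\square$

\medskip\noindent
7.4 {\it Proof of Theorem~\ref{Th1}} \ Send $f'\in\otimes'_p\Pi_p$ to the $\VV_\ell$-valued cusp form $F_{f_\ell\otimes f'}$. It is killed by $\cD_\ell$, because $f_\ell$ is. Since $\sigma\ne0$, there is $d<0$ with $c(d)\ne0$. Then $\cW_{e_d}\ne0$, so $F_f\ne0$ for some $f\in\Pi$. The coordinates of $f_\ell$ generate $\Pi_\infty$, so our map is nonzero. It is injective by Lemma~\ref{Lm_irr}. $\square$

\medskip\noindent
7.5 {\it Proof of Corollary~\ref{Cor1}} \ In level one each $\tau_p$ is an unramified principal series, and $\epsilon(\frac12,\tau)=(-1)^k=-1$. Apply Theorem~\ref{Th1} to the tensor product of the spherical vectors. The Satake parameter of $\Pi_p$ is the product of two commuting elements of the dual group. The first is the parameter of $\tau_p$ in $\SL_2$. The second is the image of $\on{diag}(p^{1/2},p^{-1/2})$ under the principal homomorphism $\SL_2\to E_7$.

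Under $\SL_2\times E_7$ the adjoint representation is $(3,1)\oplus(2,56)\oplus(1,133)$. Under the principal $\SL_2$ of $E_7$, the representation $56$ has irreducible summands of dimensions $10,18,28$, and $133$ has summands of dimensions $2m+1$. This gives the stated $L$-function. $\square$

\end{document}
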